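# The fundamental group of a compact locally conformally Kähler manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the negative of the Lee class of a compact locally conformally Kähler (LCK) manifold is either zero or lies in the Bieri–Neumann–Strebel invariant of the fundamental group. So this group is either a Kähler group or an ascending HNN extension of a finitely generated group. No assumption is made on the metric or on the dimension. It follows that non-abelian free groups, and non-trivial free products in general, are not fundamental groups of compact LCK manifolds. We determine exactly which groups with more than one end occur. In every complex dimension at least three we obtain compact complex manifolds that are locally conformally symplectic but not homotopy equivalent to any compact LCK manifold.

## 1. Introduction

All manifolds are connected. A Hermitian form $\omega$ on a compact complex manifold $M$ of dimension $n\ge2$ is *locally conformally Kähler* if
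$$d\omega=\theta\wedge\omega,\qquad d\theta=0 .$$
It is *strict* if the Lee class $[\theta]\in H^1(M;\mathbb R)$ is non-zero. Otherwise it is globally conformal to a Kähler form. We call the fundamental group of a compact LCK manifold, strict or not, an *LCK group*.

Every finitely presented group is the fundamental group of a compact complex threefold [T]. Every closed almost complex manifold with $b_1>0$ carries a locally conformally symplectic form with non-exact Lee form [EM]. Kähler groups, in contrast, are very special. It is a long-standing problem to find restrictions of this kind for general LCK manifolds. Ornea and Verbitsky remark that "the topology of a LCK manifold is not controlled" [OV2, §1], and the shortage of general obstructions beyond $b_1\ne0$ is noted again in [Sta]. The simplest test case is whether a free group of rank two is an LCK group.

### Previous results

* Kähler groups have at most one end. A Kähler group with positive first $\ell^2$-Betti number is commensurable with a surface group. These results are due to Gromov [Gr] and Arapura–Bressler–Ramachandran [ABR]. Delzant [D] computed the Bieri–Neumann–Strebel invariant of Kähler groups.
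* Kokarev and Kotschick [KK] excluded non-abelian free groups for complex surfaces and for *pluricanonical* LCK metrics. On compact manifolds, pluricanonical metrics have parallel Lee form [MM].
* Ornea and Verbitsky [OV1] described the fundamental groups of LCK manifolds *with potential*, and excluded non-abelian free groups in that class. The class omits, for example, the Oeljeklaus–Toma manifolds.
* The problem of finding compact locally conformally symplectic manifolds with no LCK metric [OV2, Open Problem 1] was solved in real dimension four, using the theory of complex surfaces [BK, BM].
* Two recent theorems hold for all compact strict LCK manifolds: they are not biholomorphic to products [Sta], and they carry no balanced metric [GO]. Both concern the complex structure.

To my knowledge, no finitely presented group with $b_1>0$ was known not to be an LCK group.

### New results

Let $\Gamma$ be a group with a finite generating set. Its Cayley graph has an edge from $\gamma$ to $\gamma s$ for each generator $s$. The Bieri–Neumann–Strebel invariant $\Sigma^1(\Gamma)$ is the set of non-zero homomorphisms $\chi:\Gamma\to\mathbb R$ such that $\{\chi\ge0\}$ spans a connected subgraph. It is independent of the generating set and is open in $\operatorname{Hom}(\Gamma,\mathbb R)$ [BNS, Str].

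**Theorem A.** *Let $(M,\omega,\theta)$ be a compact strict LCK manifold. Then*
$$-[\theta]\in\Sigma^1(\pi_1M).$$
*Consequently $\pi_1M$ is an ascending HNN extension of a finitely generated group.*

**Theorem B.**

1. *The fundamental group of a compact strict LCK manifold has vanishing first $\ell^2$-Betti number and deficiency at most one.*
2. *A finitely generated group with more than one end is an LCK group if and only if it has a finite normal subgroup with quotient $\mathbb Z$.*
3. *No free product of two non-trivial groups is an LCK group. In particular, no non-abelian free group is an LCK group.*
4. *If the fundamental group of a closed orientable $3$-manifold is an infinite LCK group, then the $3$-manifold fibres over the circle.*

**Theorem C.** *Let $M$ be a compact complex manifold. Suppose that $\pi_1M$ maps onto a group $Q$ with $b_1(Q)=b_1(M)$ and $\Sigma^1(Q)=\emptyset$. Then every LCK metric on $M$ is globally conformally Kähler. The condition $\Sigma^1(Q)=\emptyset$ holds whenever $b_1^{(2)}(Q)>0$, for instance for non-abelian free groups and for surface groups of genus at least two.*

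For surface groups, this removes the pluricanonical hypothesis from [KK, Theorem 5.3].

**Theorem D.** *For every $n\ge3$ there is a compact complex $n$-fold which carries a locally conformally symplectic form with non-exact Lee form, but is not homotopy equivalent to any compact LCK manifold.*

Theorem A is one-sided. I do not prove that $+[\theta]\in\Sigma^1(\pi_1M)$.

### The method

The proof starts from two ideas of Lübke [L].

The first is that on a non-Kähler manifold a flat bundle can have non-zero degree with respect to a Gauduchon metric, and that this degree governs the solvability of the harmonic, or "Einstein", equation. The second is that on a complex *surface*, Stokes' theorem and the Hodge–Riemann relation upgrade this trace equation to the full pluriharmonic equation [L, §5]. The second step fails in higher dimension because $\omega^{n-2}$ is not closed.

On an LCK manifold, $\omega^{n-2}$ is closed as a form with values in a flat line bundle. We cancel the monodromy of this bundle by using coefficients of non-zero degree. Concretely, we attach a harmonic function to each component of each set $\{f>t\}$ in the universal cover, where $df=-\theta$. We then average the Hodge–Riemann identity over all these functions with the weight $e^{-(n-2)t}\,dt$. The non-zero degree of the Lee bundle provides a barrier that controls the average. In this way Lübke's surface argument works in every dimension.

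The overall scheme, which passes from harmonic functions to pluriharmonic functions and then to a Riemann surface, comes from the theory of Kähler groups [Gr, ABR, NR, D].

## 2. A geometric form of Theorem A

Until the end of §5, $(M,\omega,\theta)$ is a compact strict LCK manifold of dimension $n\ge2$. We put
$$m=n-1,\qquad d^c=i(\bar\partial-\partial).$$
By Gauduchon's theorem [Ga], we may assume after a conformal change that $dd^c(\omega^m)=0$. This does not change $[\theta]$.

Let $X$ be the universal cover of $M$, and let $\Gamma$ be the deck group. Fix $x_0\in X$ and define $f:X\to\mathbb R$ by $df=-\theta$ and $f(x_0)=0$. Then
$$f\circ\gamma=f+\chi(\gamma),\qquad \chi=-[\theta]\neq0 .$$
The form $\Omega=e^f\omega$ is Kähler, and $\gamma^*\Omega=e^{\chi(\gamma)}\Omega$.

Norms and covariant derivatives always refer to the $\Gamma$-invariant metric $\omega$. We identify $\Gamma$-invariant forms on $X$ with forms on $M$.

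A real function $u$ is *harmonic* if $dd^cu\wedge\omega^m=0$. This is ordinary harmonicity for the Kähler metric $\Omega$. Put
$$G=e^{-mf}.$$
Since $G\,\Omega^m=\omega^m$ and $\Omega$ is closed, the Gauduchon condition says that **$G$ is harmonic**. Equivalently,
$$dd^cf\wedge\omega^m=m\,df\wedge d^cf\wedge\omega^m. \tag{2.1}$$
The integral of (2.1) over $M$ is positive. Up to a constant factor it is Lübke's degree of the flat line bundle with holonomy $e^\chi$.

Harmonicity is $\Gamma$-invariant and $\Gamma$ acts cocompactly. So Harnack's inequality and interior elliptic estimates give constants $C_k$ such that
$$|\nabla^ku|\le C_k\,u\quad\text{on }X \tag{2.2}$$
for every non-negative harmonic function $u$ on $X$.

Let $\mathcal C_t$ be the set of connected components of $\{f>t\}$. Call a component *high* if $f$ is unbounded on it. Our main task is to prove the following.

**Theorem 2.1.** *For every $t\in\mathbb R$, the set $\{f>t\}$ has exactly one high component.*

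We first show that this implies Theorem A.

Choose $\tau\in\Gamma$ with $\chi(\tau)>0$, and a path $c$ from $x_0$ to $\tau x_0$. Choose a relatively compact connected open set $W\supset c$ with $\Gamma W=X$. Fix $R>\sup_Wf-\inf_Wf$. Given $x\in\gamma W$, join $x$ to $\gamma x_0$ inside $\gamma W$, and then follow $\gamma c,\gamma\tau c,\gamma\tau^2c,\dots$. Along this ray $f>f(x)-R$ and $f\to+\infty$. Hence
$$\text{if } f(x)\ge t+R,\text{ then $x$ lies in a high component of }\{f>t\}. \tag{2.3}$$
In particular high components exist. Moreover, if $\{f>t_0\}$ has at least two high components, then so does $\{f>t\}$ for every $t\ge t_0$.

**Proof of Theorem A, assuming Theorem 2.1.** Use the finite generating set $\{s: sW\cap W\ne\emptyset\}$, which contains $\tau$.

Let $\chi(\gamma)\ge0$. By (2.3) and Theorem 2.1, there is a path from $x_0$ to $\gamma x_0$ in $\{f>-R\}$. Covering it by translates of $W$ gives an edge path from $1$ to $\gamma$ in $\{\chi>-2R\}$.

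Choose $N$ with $N\chi(\tau)\ge2R$. Apply the preceding paragraph to $\tau^{-N}\gamma\tau^N$, and translate the resulting path on the left by $\tau^N$. This gives an edge path from $\tau^N$ to $\gamma\tau^N$ in $\{\chi\ge0\}$. Edges labelled $\tau$ join $1$ to $\tau^N$, and $\gamma$ to $\gamma\tau^N$, inside $\{\chi\ge0\}$. Thus $\chi\in\Sigma^1(\Gamma)$.

The last assertion of Theorem A follows from the next lemma, which is standard. ∎

**Lemma 2.2** ([BNS]). *Let $Q$ be finitely generated with $\Sigma^1(Q)\ne\emptyset$. Then $Q$ is an ascending HNN extension of a finitely generated group. Moreover $Q$ has subgroups $Q_k$ of every finite index $k$ whose numbers of generators are bounded independently of $k$.*

*Proof.* Since $\Sigma^1(Q)$ is open and invariant under positive scaling, it contains a surjection $\nu:Q\to\mathbb Z$. Choose generators $s,a_1,\dots,a_r$ with $\nu(s)=1$ and $\nu(a_i)=0$. Connectedness of $\{\nu\ge0\}$ shows that $\ker\nu$ is generated by the elements $s^ja_is^{-j}$ with $j\ge0$.

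So for large $N$, the group $H=\langle s^ja_is^{-j}:0\le j\le N,\ 1\le i\le r\rangle$ contains every $s^{-1}a_is$. Then $s^{-1}Hs\subset H$, and $\ker\nu$ is the increasing union of the groups $s^jHs^{-j}$. Thus $Q$ is an ascending HNN extension of $H$. The subgroup $Q_k=\nu^{-1}(k\mathbb Z)$ is generated by $H$ and $s^k$. ∎

## 3. The harmonic functions attached to the components

Put
$$G_t=e^{-m(f-t)},\qquad \mu_t=\min(1,G_t),\qquad \Omega_t=e^{f-t}\omega=e^{-t}\Omega .$$
Then $G_t$ is harmonic, $\{f>t\}=\{G_t<1\}$, and $d\Omega_t=0$.

For $A\in\mathcal C_t$, let $s_A$ be equal to $1-G_t$ on $A$ and to $0$ elsewhere. This function is continuous, because $f=t$ on $\partial A$.

**Lemma 3.1.** *The function $s_A$ has a least harmonic majorant $h_A$ on $X$. These functions have the following properties.*

1. *$h_A\ge0$ on $X$, $\;h_A\ge1-G_t$ on $A$, and $\sum_{A\in\mathcal C_t}h_A\le1$.*
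2. *$h_{\gamma A}\circ\gamma=h_A$, where $\gamma A\in\mathcal C_{t+\chi(\gamma)}$.*
3. *If $t\le t'$ and $A'\in\mathcal C_{t'}$ is contained in $A\in\mathcal C_t$, then $h_{A'}\le h_A$.*
4. *For every $k\ge1$,*
$$\sum_{A\in\mathcal C_t}|\nabla^kh_A|\le2C_k\,\mu_t. \tag{3.1}$$

*Proof.* Exhaust $X$ by relatively compact smooth domains $D_j$. Let $h_{A,j}$ be the harmonic function on $D_j$ with boundary values $s_A$. Then $0\le h_{A,j}\le1$. The maximum principle on $D_j\cap A$ gives $h_{A,j}\ge s_A$ on $D_j$. Hence $h_{A,j}$ increases with $j$. Its limit $h_A$ is a harmonic majorant of $s_A$. It is the least one, since any harmonic majorant dominates every $h_{A,j}$.

For finitely many distinct $A\in\mathcal C_t$ we have $\sum s_A\le1$, so $\sum h_{A,j}\le1$. This proves (1). Properties (2) and (3) hold for the functions $s_A$, and so they hold for their least harmonic majorants.

At a point where $f\le t$, (3.1) follows from (1) and (2.2). At a point of $A\in\mathcal C_t$ we have
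$$\sum_{A'\ne A}h_{A'}\le1-h_A\le G_t. \tag{3.2}$$
Applying (2.2) to $1-h_A$ and to each $h_{A'}$ gives (3.1) there. ∎

Define
$$v_t=1-\sum_{A\in\mathcal C_t}h_A^2,\qquad
\eta_t=\sum_{A\in\mathcal C_t}dh_A\wedge d^ch_A,\qquad
\Xi_t=\sum_{A\in\mathcal C_t}d^ch_A\wedge dd^ch_A .$$
On a compact set, each derivative of $h_A$ is bounded by a constant multiple of $h_A(x_0)$, by Harnack's inequality and (2.2). So these series converge locally uniformly with all derivatives. The $(1,1)$-form $\eta_t$ is semipositive. By (3.1) and (3.2),
$$|\nabla^kv_t|\le C_k'\,\mu_t\quad(k\ge0),\qquad |\eta_t|\le C\mu_t^2, \tag{3.3}$$
with constants independent of $t$.

**Measurability in $t$.** Choose a dense sequence $(x_j)_{j\ge1}$ in $X$. For $t<f(x_j)$, let $A_j(t)\in\mathcal C_t$ be the component containing $x_j$. By Lemma 3.1(3), the function $h_{A_j(t)}(x)$ is monotone in $t$. It is also smooth in $x$. So it and all its $x$-derivatives are Borel functions of $(t,x)$.

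The set of $t<f(x_j)$ for which $A_j(t)$ contains none of $x_1,\dots,x_{j-1}$ is an interval $I_j$, possibly empty. A sum over $\mathcal C_t$ is the sum over the components $A_j(t)$ with $t\in I_j$. Hence all the sums over $\mathcal C_t$ used here are Borel in $(t,x)$.

**An averaged Stokes formula.** Call a family $(\alpha_t)_{t\in\mathbb R}$ of smooth forms on $X$ *admissible* if it is Borel in $(t,x)$, if it and all its $x$-derivatives are bounded on compact subsets of $\mathbb R\times X$, and if
$$\gamma^*\alpha_{t+\chi(\gamma)}=\alpha_t\qquad(\gamma\in\Gamma).$$
The families $G_t,\Omega_t,v_t,\eta_t,\Xi_t$ are admissible. Admissibility is preserved by wedge products, by $d$ and by $d^c$.

If $(\alpha_t)$ is admissible and $\kappa\in C_c^\infty(\mathbb R)$, then $\int_{\mathbb R}\kappa(f-t)\,\alpha_t\,dt$ is a smooth $\Gamma$-invariant form on $X$. When $\alpha_t$ has degree $2n-1$, Stokes' theorem on $M$ gives
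$$\int_M\int_{\mathbb R}\Big(\kappa(f-t)\,d\alpha_t+\kappa'(f-t)\,df\wedge\alpha_t\Big)\,dt=0. \tag{3.4}$$

## 4. Pluriharmonicity

We use two pointwise identities, in which $c_n$ and $c_n'$ are positive constants. If $\beta$ is a real $(1,1)$-form with $\beta\wedge\omega^{n-1}=0$, then
$$\beta\wedge\beta\wedge\omega^{n-2}=-c_n|\beta|^2\omega^n. \tag{4.1}$$
This is the Hodge–Riemann relation. For real functions $u$ and $u'$,
$$du\wedge d^cu\wedge du'\wedge d^cu'\wedge\omega^{n-2}=c_n'\,|\partial u\wedge\partial u'|^2\omega^n. \tag{4.2}$$

**Proposition 4.1.** *For almost every $t$, all the functions $h_A$ with $A\in\mathcal C_t$ are pluriharmonic.*

*Proof.* Put
$$P_t=e^{(n-2)(f-t)}\sum_{A\in\mathcal C_t}|dd^ch_A|^2,\qquad
E_t=e^{(n-2)(f-t)}\sum_{A\in\mathcal C_t}|dh_A|^2 .$$
Since $0\le n-2\le2m$, we have $e^{(n-2)(f-t)}\mu_t^2\le1$. So (3.1) gives the uniform bound
$$E_t\le4C_1^2\quad\text{on }X,\text{ for all }t. \tag{4.3}$$

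Consider the admissible family $\alpha_t=\Xi_t\wedge\Omega_t^{n-2}$. The form $\Omega_t$ is closed and each $h_A$ is harmonic, so (4.1) gives
$$d\alpha_t=-c_nP_t\,\omega^n .$$
Since $|df|=|\theta|$ is bounded, we also have $|df\wedge\alpha_t|\le C\,P_t^{1/2}E_t^{1/2}$.

For $\kappa\in C_c^\infty(\mathbb R)$, the number
$$I(\kappa)=\int_M\Big(\int_{\mathbb R}\kappa(f-t)^2P_t\,dt\Big)\omega^n$$
is finite. Apply (3.4) with $\kappa^2$ in place of $\kappa$. By the Cauchy–Schwarz inequality and (4.3),
$$I(\kappa)\le C'\,I(\kappa)^{1/2}\Big(\int_{\mathbb R}\kappa'(s)^2\,ds\Big)^{1/2},$$
where $C'$ does not depend on $\kappa$.

Take $\kappa(s)=\kappa_0(s/r)$, where $\kappa_0\in C_c^\infty(\mathbb R)$ equals $1$ on $[-1,1]$. Then $I(\kappa)=O(1/r)$. Letting $r\to\infty$ shows that $P_t(x)=0$ for almost every $(t,x)\in\mathbb R\times X$. By Fubini's theorem and continuity in $x$, we get $P_t\equiv0$ for almost every $t$. ∎

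In particular,
$$dd^cv_t=-2\eta_t\quad\text{for almost every }t. \tag{4.4}$$

For the rest of this section, **suppose that Theorem 2.1 fails**. By the remark after (2.3), there is then a $t_0$ such that $\{f>t\}$ has two distinct high components $A,A'$ for every $t\ge t_0$. By (3.2), $\sup_Ah_A=1$ and $\inf_{A'}h_A=0$. So $h_A$ is not constant, and
$$\eta_t\not\equiv0\quad\text{for all }t\ge t_0. \tag{4.5}$$

**Proposition 4.2.** *Under this assumption, $G$ is pluriharmonic.*

*Proof.* Define
$$\Theta_a=\int_{\mathbb R}e^{-at}\eta_t\,dt\quad\Big(\frac m2\le a\le m\Big),\qquad
\psi_a=(m-a)\int_{\mathbb R}e^{-at}v_t\,dt\quad\Big(\frac m2\le a<m\Big).$$
By (3.3), $|\eta_t|\le C\min(1,e^{2m(t-f)})$. So the first integral converges, and $\Theta_a\to\Theta_m$ locally uniformly as $a\to m$. The form $\Theta_m$ is semipositive. By (4.5) it is not identically zero.

For the second integral, note that
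$$\int_{\mathbb R}e^{-at}\mu_t\,dt=\frac{m}{a(m-a)}\,e^{-af}.$$
So $\psi_a$ is smooth, and (3.3) gives $|\nabla^k\psi_a|\le2C_k'e^{-af}$ for all $k\ge0$. By admissibility and (4.4),
$$\psi_a\circ\gamma=e^{-a\chi(\gamma)}\psi_a,\qquad dd^c\psi_a=-2(m-a)\,\Theta_a. \tag{4.6}$$

Along some sequence $a\to m$, the functions $\psi_a$ therefore converge in $C^\infty_{\rm loc}$ to a function $\psi$ satisfying
$$dd^c\psi=0,\qquad\psi\circ\gamma=e^{-m\chi(\gamma)}\psi .$$
The quotient $\psi/G$ is $\Gamma$-invariant, so it attains a maximum $c$. The harmonic function $\psi-cG$ is non-positive and vanishes somewhere. Hence $\psi=cG$. It remains to show that $c\ne0$.

Put $p=e^{-(m-a)f}$. By (2.1),
$$dd^cp\wedge\Omega^m=-a(m-a)\,p\;df\wedge d^cf\wedge\Omega^m .$$
The form $(p\,d^c\psi_a-\psi_a\,d^cp)\wedge\Omega^m$ is $\Gamma$-invariant. Its differential is $(p\,dd^c\psi_a-\psi_a\,dd^cp)\wedge\Omega^m$. Integrate this over $M$, use (4.6), and divide by $m-a$. The result is
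$$2\int_Me^{af}\,\Theta_a\wedge\omega^m=a\int_Me^{af}\psi_a\;df\wedge d^cf\wedge\omega^m .$$
In the limit,
$$2\int_Me^{mf}\,\Theta_m\wedge\omega^m=mc\int_Mdf\wedge d^cf\wedge\omega^m .$$
The left side is positive. So $c>0$, and $G=\psi/c$ is pluriharmonic. ∎

**Proposition 4.3.** *Under the same assumption, for almost every $t$ we have $\partial h_A\wedge\partial G=0$ for all $A\in\mathcal C_t$.*

*Proof.* Consider the admissible family
$$\alpha_t=d^cv_t\wedge dG_t\wedge d^cG_t\wedge\Omega_t^{n-2}.$$
Since $dG_t$ is a multiple of $df$, we have $df\wedge\alpha_t=0$. By Proposition 4.2, the form $dG_t\wedge d^cG_t$ is closed. So (4.4) and (4.2) give, for almost every $t$,
$$d\alpha_t=-2c_n'\,e^{(n-2)(f-t)}\sum_{A\in\mathcal C_t}|\partial h_A\wedge\partial G_t|^2\,\omega^n .$$
Formula (3.4), applied with all $\kappa\ge0$, shows that this sum vanishes for almost every $(t,x)$. Fubini's theorem and continuity in $x$ finish the proof. ∎

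Proposition 4.2 is not yet a contradiction, since $G$ is pluriharmonic on the Inoue surfaces with Tricerri's metric. The next section deals with this case.

## 5. A factorisation lemma and the proof of Theorem 2.1

Let $\mathbb H$ be the upper half-plane.

**Lemma 5.1.** *Let $\Gamma$ act cocompactly by biholomorphisms on a connected complex manifold $X$. Let $w:X\to\mathbb H$ be a holomorphic map with*
$$w\circ\gamma=a_\gamma w+b_\gamma,\qquad a_\gamma>0,\quad b_\gamma\in\mathbb R,$$
*and suppose that $a_\gamma\ne1$ for some $\gamma$. Then $w$ is surjective. Moreover, every holomorphic function $F$ on $X$ with $dF\wedge dw=0$ has the form $F_0\circ w$, with $F_0$ holomorphic on $\mathbb H$.*

We use the factorisation theorem of Mattei and Moussu [MaMo]:

> Let $z$ be a holomorphic germ vanishing at $0\in\mathbb C^n$ which is not a proper power. Then every holomorphic germ $F$ with $dF\wedge dz=0$ equals $\ell\circ z$ for some convergent power series $\ell$ in one variable.

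The Riemann surface constructed in Steps 1 and 2 is an instance of Stein's complex base [Ste]. We give the construction for completeness.

*Proof.* The map $w$ is non-constant, because $\operatorname{Im}w\circ\gamma=a_\gamma\operatorname{Im}w$. Let
$$\mathcal A=\{F\in\mathcal O(X):dF\wedge dw=0\}.$$
This set contains $w$ and is $\Gamma$-invariant.

**Step 1: charts.** A *chart* is a triple $(U,z,\varphi)$ such that:

* $U\subset X$ is open and connected, and $z:U\to\mathbb C$ is holomorphic and non-constant;
* $\varphi=(\varphi_F)_{F\in\mathcal A}$ is a family of holomorphic functions on the open set $z(U)$, with $F=\varphi_F\circ z$ on $U$;
* the map $\varphi:z(U)\to\mathbb C^{\mathcal A}$ is injective.

We show that every $x\in X$ lies in a chart. Write the germ of $w-w(x)$ at $x$ as $z^k$ with $k$ maximal. By the factorisation theorem, each $F\in\mathcal A$ equals $\ell_F\circ z$ near $x$.

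Choose a holomorphic disc $c:\{|\zeta|<r\}\to X$ centred at $x$ with $z\circ c=\zeta^p$ for some $p\ge1$. The Taylor series of $F\circ c$ is $\ell_F(\zeta^p)$. So all the series $\ell_F$ converge on the same disc $\{|\xi|<r^p\}$.

Let $e$ be the largest integer such that every $\ell_F$ is a series in $\xi^e$. It divides $k$. After replacing $z$ by $z^e$ and $k$ by $k/e$, we may assume that $e=1$.

If $\ell_F(\xi)=\ell_F(\xi')$ for all $F$, then taking $F=w$ gives $\xi'=\varepsilon\xi$ with $\varepsilon^k=1$. For each such $\varepsilon\ne1$, some function $\ell_F(\varepsilon\xi)-\ell_F(\xi)$ is not identically zero, and so it has no zero in a small punctured disc. Hence $(\ell_F)_F$ is injective on a small disc. A small connected neighbourhood of $x$ now gives a chart.

Next let $(U,z,\varphi)$ and $(U',z',\varphi')$ be two charts. On $U\cap U'$ the functions $z$ and $z'$ have the same fibres. So $z'=\lambda\circ z$ for a bijection $\lambda$ between their images, and $\varphi'\circ\lambda=\varphi$. Restricting to discs on which $z$ has the form $\mathrm{const}+\zeta^p$ shows that $\lambda$ is holomorphic.

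**Step 2: the Riemann surface.** Form the disjoint union of the sets $z(U)$ over all charts. Identify $\xi\in z(U)$ with $\xi'\in z'(U')$ when there is a germ of biholomorphism $\lambda$ with $\lambda(\xi)=\xi'$ and $\varphi'\circ\lambda=\varphi$.

This is an open equivalence relation, and it is trivial on each $z(U)$. So the quotient $S$ is a one-dimensional complex manifold, a priori not Hausdorff. By Step 1, the maps $z$ glue to a holomorphic surjection $q:X\to S$. Thus $S$ is connected. Each $F\in\mathcal A$ equals $\widehat F\circ q$ for a holomorphic function $\widehat F$ on $S$. The group $\Gamma$ permutes the charts, so it acts on $S$ by biholomorphisms, and $q$ is equivariant.

We check that $S$ is Hausdorff. Suppose that $y,y'\in S$ cannot be separated. Then $\widehat w$ takes the same value $w_0$ at both points. Choose coordinates centred at $y$ and $y'$ in which
$$\widehat w=w_0+\xi^d,\qquad \widehat w=w_0+\xi'^{\,d'} .$$
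Let $\varphi$ and $\varphi'$ denote the family $(\widehat F)_F$ in these coordinates. For small $r$, they are injective on the discs $|\xi|<r^{d'}$ and $|\xi'|<r^d$ respectively.

These two discs overlap in $S$. The transition map $\lambda$ preserves $\widehat w$. So on some non-empty open subset of $\{0<|u|<r\}$ we have $\lambda(u^{d'})=\varepsilon u^d$, with $\varepsilon^{d'}=1$. By the identity theorem,
$$\varphi(u^{d'})=\varphi'(\varepsilon u^d)\qquad\text{for all }|u|<r .$$
Injectivity forces $d=d'$. Then $\varphi(\xi)=\varphi'(\varepsilon\xi)$, and so $y=y'$.

We now have a Riemann surface $S$ with a cocompact action of $\Gamma$, and a non-constant equivariant holomorphic map $\widehat w:S\to\mathbb H$. In particular $S$ is hyperbolic, and $\Gamma$ preserves its Poincaré metric.

**Step 3: $\widehat w$ has no critical point.** Suppose that the critical set $Z$ is non-empty. It is closed, discrete and $\Gamma$-invariant. It is infinite, because $\operatorname{Im}\widehat w$ takes infinitely many values on each orbit. Fix distinct points $y,y'\in Z$.

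Let $\Lambda$ be the image of $\Gamma$ in the isometry group of $S$. We claim that $\Lambda$ is discrete. Suppose that $g_i\to\mathrm{id}$ in $\Lambda$. For large $i$, $g_i$ fixes $y$ and $y'$. Its differential at $y$ is then a rotation which permutes the finitely many initial vectors of shortest geodesics from $y$ to $y'$. These rotations tend to the identity, so they are eventually trivial. Hence $g_i=\mathrm{id}$ for large $i$, which proves the claim.

So $\Lambda$ acts properly discontinuously, and $S/\Lambda$ is a compact oriented orbifold. The $1$-form
$$\alpha=\frac{d\operatorname{Re}\widehat w}{\operatorname{Im}\widehat w}$$
is $\Lambda$-invariant. Its differential is the pull-back of the hyperbolic area form of $\mathbb H$, which is non-negative and not identically zero. This contradicts Stokes' theorem on $S/\Lambda$.

**Step 4: conclusion.** By Step 3, the hyperbolic metric of $\mathbb H$ pulls back to a Riemannian metric on $S$. This metric is $\Gamma$-invariant, so it is complete by cocompactness. A local isometry from a complete manifold to a connected manifold is a covering map. Since $\mathbb H$ is simply connected, $\widehat w$ is a biholomorphism.

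Thus $w=\widehat w\circ q$ is surjective, and $F=(\widehat F\circ\widehat w^{-1})\circ w$ for every $F\in\mathcal A$. ∎

**Proof of Theorem 2.1.** Suppose that the theorem fails. By Proposition 4.2, $G$ is a positive pluriharmonic function on the simply connected manifold $X$. So $G=\operatorname{Im}w$ for a holomorphic map $w:X\to\mathbb H$. The holomorphic function $w\circ\gamma-e^{-m\chi(\gamma)}w$ is real-valued, and hence constant. Since $\chi\ne0$, Lemma 5.1 applies to $w$.

Choose $t\ge t_0$ for which the conclusions of Propositions 4.1 and 4.3 hold. Let $A\neq A'$ be high components of $\{f>t\}$. Then $h_A=\operatorname{Re}F$ for a holomorphic function $F$ with $dF\wedge dw=0$. By Lemma 5.1, $w$ is surjective and $h_A=h\circ w$ for a continuous function $h$ on $\mathbb H$.

Consider the strip
$$\Pi=\{\zeta\in\mathbb H:\operatorname{Im}\zeta<\tfrac12e^{-mt}\}.$$
Every point of $\Pi$ is of the form $w(x)$ with $G_t(x)<\frac12$. Such a point $x$ lies in $\{f>t\}$. By (3.2), $h_A(x)>\frac12$ if $x\in A$, and $h_A(x)<\frac12$ if $x$ lies in another component. Both cases occur, because $A$ and $A'$ are high.

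So on the connected set $\Pi$, the continuous function $h$ takes values above and below $\frac12$ but never takes the value $\frac12$. This is a contradiction. ∎

This completes the proof of Theorem A.

## 6. Proofs of Theorems B, C and D

Let $Q$ be finitely generated with $\Sigma^1(Q)\ne\emptyset$, and let $Q_k$ be the subgroups of Lemma 2.2. The first $\ell^2$-Betti number is multiplicative in the index and is bounded by the number of generators [Lü]. So $k\,b_1^{(2)}(Q)=b_1^{(2)}(Q_k)$ is bounded as $k\to\infty$. This is Lück's argument for mapping tori, and it gives
$$\Sigma^1(Q)\ne\emptyset\ \Longrightarrow\ b_1^{(2)}(Q)=0. \tag{6.1}$$

**Proof of Theorem B.**

(1) The first assertion follows from Theorem A and (6.1). If a group has deficiency at least two, then by Reidemeister–Schreier its subgroups of index $k$ have deficiency at least $k+1$. They therefore need at least $k+1$ generators. This is excluded by Theorem A and Lemma 2.2.

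(2) We use two known facts [ABR; ABCKT, Chapter 4]: a Kähler group has at most one end, and a finitely presented group with infinitely many ends has $b_1^{(2)}>0$.

Let $\Gamma$ be an LCK group with more than one end. By the first fact, it is the fundamental group of a strict LCK manifold, so $b_1(\Gamma)>0$. By the second fact and (1), it has exactly two ends, so it is virtually infinite cyclic. Since $b_1(\Gamma)>0$, it maps onto $\mathbb Z$, and the kernel is finite.

Conversely, let $\nu:\Gamma\to\mathbb Z$ be a surjection with finite kernel $K$, and let $\nu(\tau)=1$. Some power $\tau^k$ with $k\ge1$ is central. The group $E=\Gamma/\langle\tau^k\rangle$ is finite, and $K$ injects into it.

By Serre's construction [Se, §20], there are a unitary representation $V$ of $E$ and an invariant smooth complete intersection surface $Y\subset\mathbb P(V)$ on which $E$ acts freely. Let $Y^*\subset V\setminus\{0\}$ be the punctured cone over $Y$. By the Lefschetz theorem, $Y$ is simply connected and $\pi_2(Y)\to\pi_2(\mathbb P(V))$ is onto. The homotopy sequence of the $\mathbb C^*$-bundle $Y^*\to Y$ then shows that $Y^*$ is simply connected.

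Let $\gamma\in\Gamma$ act on $Y^*$ by $v\mapsto2^{\nu(\gamma)}\bar\gamma v$, where $\bar\gamma$ is the image of $\gamma$ in $E$. This action is free, properly discontinuous and cocompact. It preserves the LCK form $|v|^{-2}dd^c|v|^2$. So $Y^*/\Gamma$ is a compact LCK threefold with fundamental group $\Gamma$.

(3) A finitely generated free product of two non-trivial groups has infinitely many ends, unless it is $\mathbb Z/2*\mathbb Z/2$. The latter group has two ends and does not map onto $\mathbb Z$. Both cases are excluded by (2).

(4) An infinite fundamental group of a closed $3$-manifold is not a Kähler group [DS]. So by Theorem A its invariant $\Sigma^1$ is non-empty. By [BNS, Theorem E] and the Poincaré conjecture, $\Sigma^1$ of a closed orientable $3$-manifold consists of the classes of nowhere vanishing closed $1$-forms. A closed manifold with such a form fibres over the circle, by Tischler's theorem. ∎

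**Proof of Theorem C.** Suppose that $M$ has a strict LCK metric. Since $b_1(Q)=b_1(M)$, the homomorphism $\chi=-[\theta]$ factors through a non-zero homomorphism $\chi_Q:Q\to\mathbb R$. By Theorem A, the subgraph $\{\chi\ge0\}$ of a Cayley graph of $\pi_1M$ is connected. It maps onto the subgraph $\{\chi_Q\ge0\}$ of the corresponding Cayley graph of $Q$. Hence $\chi_Q\in\Sigma^1(Q)$, a contradiction. The last sentence of the theorem follows from (6.1). ∎

**Proof of Theorem D.** The manifold $(S^1\times S^3)\#(S^1\times S^3)$ has a conformally flat metric. Its twistor space $Z$ is a compact complex threefold [AHS]. Since $Z$ is an $S^2$-bundle over this manifold, $\pi_1Z$ is free of rank two.

Put $M=Z\times\mathbb{CP}^{n-3}$. Since $b_1(M)>0$, the theorem of Eliashberg and Murphy [EM] quoted in the introduction gives a locally conformally symplectic form on $M$ with non-exact Lee form. By Theorem B(3), no compact LCK manifold has the same fundamental group as $M$. ∎

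## References

[ABCKT] J. Amorós, M. Burger, K. Corlette, D. Kotschick, D. Toledo, *Fundamental groups of compact Kähler manifolds*, Math. Surveys Monogr. 44, AMS, 1996.

[ABR] D. Arapura, P. Bressler, M. Ramachandran, On the fundamental group of a compact Kähler manifold, *Duke Math. J.* 68 (1992).

[AHS] M. Atiyah, N. Hitchin, I. Singer, Self-duality in four-dimensional Riemannian geometry, *Proc. Roy. Soc. London A* 362 (1978).

[BK] G. Bande, D. Kotschick, Contact pairs and locally conformally symplectic structures, *Contemp. Math.* 542 (2011).

[BM] G. Bazzoni, J. C. Marrero, Locally conformal symplectic nilmanifolds with no locally conformal Kähler metrics, *Complex Manifolds* 4 (2017).

[BNS] R. Bieri, W. Neumann, R. Strebel, A geometric invariant of discrete groups, *Invent. Math.* 90 (1987).

[D] T. Delzant, L'invariant de Bieri–Neumann–Strebel des groupes fondamentaux des variétés kählériennes, *Math. Ann.* 348 (2010).

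[DS] A. Dimca, A. Suciu, Which 3-manifold groups are Kähler groups?, *J. Eur. Math. Soc.* 11 (2009).

[EM] Y. Eliashberg, E. Murphy, Making cobordisms symplectic, *J. Amer. Math. Soc.* 36 (2023).

[Ga] P. Gauduchon, La 1-forme de torsion d'une variété hermitienne compacte, *Math. Ann.* 267 (1984).

[GO] G. Gentili, A. Otiman, On the existence of special Hermitian metrics on lcK manifolds, arXiv:2612.03955.

[Gr] M. Gromov, Sur le groupe fondamental d'une variété kählérienne, *C. R. Acad. Sci. Paris* 308 (1989).

[KK] G. Kokarev, D. Kotschick, Fibrations and fundamental groups of Kähler–Weyl manifolds, *Proc. Amer. Math. Soc.* 138 (2010); arXiv:0811.1952.

[L] M. Lübke, Flat connections, Higgs operators, and Einstein metrics on compact Hermitian manifolds, *Doc. Math.* 4 (1999).

[Lü] W. Lück, *$L^2$-invariants: theory and applications to geometry and K-theory*, Springer, 2002.

[MaMo] J.-F. Mattei, R. Moussu, Holonomie et intégrales premières, *Ann. Sci. École Norm. Sup.* 13 (1980).

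[MM] A. Moroianu, S. Moroianu, On pluricanonical locally conformally Kähler manifolds, *Int. Math. Res. Not.* (2017).

[NR] T. Napier, M. Ramachandran, Structure theorems for complete Kähler manifolds and applications to theorems of Lefschetz type, *Geom. Funct. Anal.* 5 (1995).

[OV1] L. Ornea, M. Verbitsky, Topology of locally conformally Kähler manifolds with potential, *Int. Math. Res. Not.* (2010).

[OV2] L. Ornea, M. Verbitsky, A report on locally conformally Kähler manifolds, *Contemp. Math.* 542 (2011); arXiv:1002.3473.

[Se] J.-P. Serre, Sur la topologie des variétés algébriques en caractéristique $p$, *Symposium Internacional de Topología Algebraica*, Mexico, 1958.

[Sta] M. Stanciu, On products of locally conformally Kähler manifolds, arXiv:2609.05964.

[Ste] K. Stein, Analytische Zerlegungen komplexer Räume, *Math. Ann.* 132 (1956).

[Str] R. Strebel, Notes on the Sigma invariants, arXiv:1204.0214.

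[T] C. H. Taubes, The existence of anti-self-dual conformal structures, *J. Differential Geom.* 36 (1992).
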